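\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Fsc}{\mathcal{F}^{\mathrm{sc}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\covol}{covol}
\renewcommand{\epsilon}{\varepsilon}

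\title{Towards the density hypothesis for $L$-functions on $\mathrm{GL}(m)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove zero density estimates for newforms of level $q$ on $\GL(m)$ that are close to the density hypothesis in every large degree. The hypothesis predicts the exponent $2$. We obtain $2+\frac{1}{m-1}$ for $\sigma>\frac34$. For forms with a depth zero supercuspidal component at a fixed prime we obtain $2.279+\frac1{m-1}$ for all $\sigma\geq\frac12$, and we show that the Lindel\"of hypothesis implies the exponent $2$. The proofs rest on a bound for Hecke operators in the cusp of the space of lattices. Applications include a density theorem for exceptions to the Ramanujan conjecture and a large sieve inequality that reaches the size of the family.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

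\subsection{Zero density estimates}
For many arithmetic purposes it is enough to know that violations of the generalized Riemann hypothesis are rare. The benchmark is the \emph{density hypothesis}: a family of $V$ $L$-functions should have $O(V^{2(1-\sigma)+\epsilon})$ zeros of bounded height and real part at least $\sigma$. For the zeta function, Ingham \cite{Ingham} deduced the corresponding statement from the Lindel\"of hypothesis, and large value estimates for Dirichlet polynomials give it with $2$ replaced by $12/5$ \cite{Huxley} and by $30/13$ \cite{GM}. Much stronger results in degree one have recently been announced \cite{OAI,Alpoge}. They do not cover general cusp forms on $\GL(m)$, and we make no use of them.

The difficulty in higher rank is that there are about $q^{m-1}$ cusp forms of conductor $q$, while the large sieve coming from the Kuznetsov formula applies only to Dirichlet polynomials of length $q$. In this paper we give a different method, which saves a fixed proportion of the exponent $m-1$.

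Fix $m\geq2$ and a bounded interval $\mathcal I$. Let $\cF(q)$ be the set of cuspidal automorphic representations of $\mathrm{PGL}_m(\A_\Q)$ attached to Hecke--Maa{\ss} newforms for $\Gamma_0(q)\subseteq\mathrm{SL}_m(\Z)$ with Laplace eigenvalue in $\mathcal I$. Its expected size is
\[
V(q)=[\mathrm{SL}_m(\Z):\Gamma_0(q)]=q^{m-1+o(1)}.
\]
Let $N_\pi(\sigma,T)$ count, with multiplicity, the zeros $\beta+i\gamma$ of $L(s,\pi)$ with $\beta\geq\sigma$ and $|\gamma|\leq T$. Up to powers of $T$, the known bounds are
\begin{equation}\label{eqn:known}
\sum_{\pi\in\cF(q)}N_\pi(\sigma,T)\ll q^{\epsilon}\min\Big\{q^{m-1-(\sigma-\frac12)},\ q^{(6m-3)\frac{1-\sigma}{3-2\sigma}}\Big\}.
\end{equation}
The first is due to Blomer and Thorner \cite{BT}. It never saves more than $q^{1/2}$. The second follows from work of Pascadi and Thorner \cite[Theorem 1.3]{PT}, which improves on \cite{HT}. It is trivial for $\sigma\leq\frac34$.

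Our main result concerns a subfamily defined by one local condition. Fix a prime $\ell$, and for $\ell^m\,\|\,q$ put
\[
\Fsc(q)=\{\pi\in\cF(q)\colon \pi_\ell\text{ is supercuspidal}\}.
\]
The condition has positive Plancherel measure, so the expected size is again $V(q)$. Define
\begin{equation}\label{eqn:kappa}
\kappa(y)=\begin{cases} y+\frac{m-1}{2}(1-2y)\log\frac1{1-2y}&\text{if }0\leq y\leq\frac12,\\ y(1-y)&\text{if }\frac12<y\leq1,\end{cases}
\end{equation}
where $\kappa(\frac12)=\frac12$. Note that $\kappa(y)\leq m/2$. Implied constants may depend on $m$, $\mathcal I$, $\ell$, $\epsilon$ and on any parameter that is declared fixed.

\begin{theorem}\label{thm:ZDE}
Fix $\frac12\leq\sigma\leq1$. If $T\geq2$, then
\[
\sum_{\pi\in\Fsc(q)}N_\pi(\sigma,T)\ll T^{m^2}V(q)^{2(1-\sigma)+\epsilon}q^{\frac12\kappa(2\sigma-1)}\ll T^{m^2}V(q)^{(2.279+\frac1{m-1})(1-\sigma)+\epsilon}.
\]
\end{theorem}

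The last exponent is less than $12/5$ for $m\geq10$ and less than $30/13$ for $m\geq36$. The first bound saves at least $q^{(m-2)(\sigma-1/2)}$, compared with $q^{\sigma-1/2}$ in \eqref{eqn:known}. To the right of $\frac34$ no local condition is needed, and we reach the density hypothesis in the limit of large degree.

\begin{theorem}\label{thm:ZDE2}
Fix $\frac34<\sigma\leq1$. If $q\geq1$ and $T\geq2$, then
\[
\sum_{\pi\in\cF(q)}N_\pi(\sigma,T)\ll T^{m^2}q^{(2m-3+2\sigma)(1-\sigma)+\epsilon}\ll T^{m^2}V(q)^{(2+\frac1{m-1})(1-\sigma)+\epsilon}.
\]
\end{theorem}

This exponent of $q$ is at most half of the second one in \eqref{eqn:known}. We also extend Ingham's theorem to every degree.

\begin{theorem}\label{thm:Lindelof}
Assume that $L(\frac12+it,\pi)\ll(q(1+|t|))^\epsilon$ for all $\epsilon>0$, uniformly for $\pi\in\Fsc(q)$ and $t\in\R$. Fix $\frac12\leq\sigma\leq1$. If $T\geq2$, then
\[
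\sum_{\pi\in\Fsc(q)}N_\pi(\sigma,T)\ll T^{m^2}V(q)^{2(1-\sigma)+\epsilon}.
\]
\end{theorem}

\begin{remark}
We do not prove the density hypothesis itself. For $\frac12<\sigma<\frac34$ our unconditional exponent does not tend to $2$ as $m\to\infty$, and we are unable to remove the condition at $\ell$. The dependence on $T$ is merely polynomial. Because of the factor $q^\epsilon$, the estimate of \cite{BT} remains stronger at distance $o(1)$ from the critical line.
\end{remark}

All three theorems follow from a large value estimate for the Hecke eigenvalues $\lambda_\pi(n)$. Fix $\eta>0$, and consider
\begin{equation}\label{eqn:D}
D(\pi)=\sum_{\substack{X<n\leq2X\\ (n,q)=1}}a_n\lambda_\pi(n),\qquad \sum_n|a_n|^2\leq1,\qquad q^\eta\leq X\leq q^{1/\eta}.
\end{equation}

\begin{theorem}\label{thm:LV}
Fix $0<y\leq1$. The number of $\pi\in\Fsc(q)$ with $|D(\pi)|^2\geq X^y$ is
\[
\ll V(q)^{1-y+\epsilon}X^{\kappa(y)}.
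\]
If $y>\frac12$, the same holds with $\cF(q)$ in place of $\Fsc(q)$.
\end{theorem}

For $y>\frac12$, and for all $y$ as $\log X/\log q\to0$, this is the bound that an optimal large sieve would give when applied to the powers of $D$.

The proof uses no trace formula. Suppose that there are $R$ exceptional forms, and let $\cH$ be their span. Aligning their first Fourier coefficients gives a unit vector in $\cH$ with mass about $R/V(q)$ very far out in the cusp of the space of lattices. On the other hand, every element of $\cH$ is the image of a much smaller one under the operator $\cT=\sum a_nT_n$. We show that far enough out in the cusp $\cT$ has norm $O(q^\epsilon)$. So the mass of elements of $\cH$ decays exponentially along the cusp, and this bounds $R$.

The Rankin--Selberg method bounds $\cT$ with a loss equal to the number of short vectors of the lattice, or to the number of short vectors of its dual. The main new step, Proposition \ref{prop:local}, factors $\cT$ into two operators, each of which leaves one of these two sets unchanged. The condition at $\ell$ serves only to keep functions cuspidal when we cut them off.

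Several ingredients have precedents. Rankin--Selberg positivity for linear combinations of cusp forms underlies \cite{DK,LP,PT}. Soundararajan \cite{Sound} used Hecke relations to compare the mass of a Maa{\ss} form at different heights in the cusp. Our factorization is modelled on the proof of Haagerup's inequality \cite{Haagerup}, and the weight in Lemma \ref{lem:weight} plays the role of a Margulis function \cite{EMM}. The zero detection follows classical lines, cf.\ \cite[Chapter 10]{IK}.

\subsection{Applications}

\subsubsection{Exceptions to the Ramanujan conjecture}
Let $\alpha_{j,\pi}(p)$ be the Satake parameters of $\pi$. For prime $q$, Blomer \cite{Blomer} showed that $\max_j|\alpha_{j,\pi}(p)|\geq p^\theta$ holds for $O(q^{m-1-4\theta+\epsilon})$ members of $\cF(q)$, which goes beyond Sarnak's density hypothesis. Lichtman and Pascadi \cite{LP} obtained $V(q)^{(1-2\theta)/(2\theta)+\epsilon}$, as well as a better bound very near the Luo--Rudnick--Sarnak threshold. We prove the linear interpolation between the trivial bound at $\theta=0$ and the Jacquet--Shalika bound at $\theta=\frac12$.

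\begin{theorem}\label{thm:Ramanujan}
Fix a prime $p$ and $0<\theta<\frac12$. If $p\nmid q$, then
\[
|\{\pi\in\Fsc(q)\colon \max_j|\alpha_{j,\pi}(p)|\geq p^\theta\}|\ll V(q)^{1-2\theta+\epsilon}.
\]
If $\theta>\frac14$, the same holds with $\cF(q)$ in place of $\Fsc(q)$.
\end{theorem}

\subsubsection{A large sieve inequality for powers}

\begin{theorem}\label{thm:moments}
Fix $k\geq1$. If $D$ is as in \eqref{eqn:D}, then
\[
\sum_{\pi\in\Fsc(q)}|D(\pi)|^{2k}\ll q^\epsilon X^{m/2}(V(q)+X^k).
\]
\end{theorem}

The factor $X^{m/2}$ does not depend on $k$. Hence high powers of a short polynomial exhibit essentially square-root cancellation up to the total length $X^k=V(q)$. The large sieve inequalities of \cite{Blomer,BT} reach $X^k\asymp q$.

\section{Properties of $L$-functions and cusp forms}

\subsection{$L$-functions}
Let $\pi\in\cF(q)$. By \cite{LRS,MS}, at every prime we have
\begin{equation}\label{eqn:LRS}
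|\alpha_{j,\pi}(p)|\leq p^{\theta_m},\qquad \theta_m=\frac12-\frac1{m^2+1},
\end{equation}
and the analogous bound holds at infinity. In particular $\lambda_\pi(n)\ll n^{1/2}$. A superscript $q$ indicates that the Euler factors at $p\mid q$ are omitted. Li's theorem \cite{Li} and the conductor bound of \cite{BH} give
\begin{equation}\label{eqn:Li}
\operatorname*{Res}_{s=1}L^q(s,\pi\times\tilde\pi)\ll q^\epsilon,\qquad \sum_{n\leq x,\ (n,q)=1}|\lambda_\pi(n)|^2\ll x(qx)^\epsilon.
\end{equation}
From \cite[Chapter 5]{IK} we use the convexity bound, the estimate $N_\pi(\frac12,T)\ll T\log qT$, and the approximate functional equation in the form
\begin{equation}\label{eqn:AFE}
|L(\tfrac12+it,\pi)|\leq2\Big|\sum_n\frac{\lambda_\pi(n)}{n^{1/2+it}}v(n)\Big|,\qquad x^jv^{(j)}(x)\ll_{j,B}\Big(1+\frac{x}{\sqrt{q(1+|t|)^m}}\Big)^{-B},
\end{equation}
where $v$ depends on $\pi$ and $t$.

\subsection{Lattices}
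Let $G=\GL_m$, with centre $Z$ and upper triangular unipotent subgroup $U$. Let $K(q)\subseteq K_0(q)\subseteq K=G(\widehat\Z)$ be the usual congruence subgroups. Put $\cX=Z(\A)G(\Q)\backslash G(\A)$, with a fixed invariant measure and the corresponding norm $\|\cdot\|$. To $g\in G(\A)$ we attach the lattice
\[
\Lambda_g=\{v\in\Q^m\colon vg_{\mathrm{fin}}\in\widehat\Z^m\}
\]
with the Euclidean norm $|vg_\infty|$. Its covolume is the adelic modulus $|\det g|$. The involution $g^\iota={}^tg^{-1}$ sends it to the dual lattice. We write $f^\iota(g)=f(g^\iota)$.

Let $\lambda_1(\Lambda)\leq\dots\leq\lambda_m(\Lambda)$ be the successive minima, and put $l_i(g)=\log(\lambda_i(\Lambda_g)|\det g|^{-1/m})$. By the theorems of Minkowski and Mahler, $\sum_il_i=O(1)$ and $l_i(g^\iota)=-l_{m+1-i}(g)+O(1)$. Take the vector with entries $\frac12(l_i(g)-l_{m+1-i}(g^\iota))$, subtract its mean, and convolve with a fixed $\iota$-invariant bump function of mass one on $G(\R)$. This gives a smooth $K$-invariant map
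\[
\mathbf x\colon\cX\to\mathcal C=\Big\{x\in\R^m\colon x_1\leq\dots\leq x_m,\ \sum_ix_i=0\Big\}
\]
with bounded derivatives, such that $\mathbf x_i=l_i+O(1)$ and $\mathbf x_i(g^\iota)=-\mathbf x_{m+1-i}(g)$. For $x\in\mathcal C$ put
\[
\delta(x)=m\max_i|x_i|,\qquad \Omega(x,c)=\{g\in\cX\colon \max_i|\mathbf x_i(g)-x_i|\leq c\}.
\]
We call $\delta(x)$ the \emph{depth} of $x$. A function \emph{has shape $x$} if it is supported in $\Omega(x,3)$.

Let $h(g)$ be the logarithm of the length of a generator of $\Lambda_g\cap\Q e_m$, minus $\frac1m\log|\det g|$. Let $E_t(g)$ be the number of $\gamma\in G(\Q)$, modulo the stabilizer of $\Q e_m$, with $h(\gamma g)\leq t$. It counts primitive vectors of normalized length at most $e^t$, up to sign. Thus $E_t(g)\geq1$ if and only if $t\geq l_1(g)$. With $u_+=\max\{u,0\}$, the standard lattice point bound and Siegel's mean value theorem give
\begin{equation}\label{eqn:count}
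E_t(g)\ll\exp\Big(\sum_i(t-\mathbf x_i(g))_+\Big),\qquad \int_\cX E_t\ll e^{mt}.
\end{equation}

Throughout, indices of Hecke operators are coprime to $q$. For a $K(q)$-invariant function $f$ on $\cX$ put
\[
T_nf(g)=n^{-\frac{m-1}2}\sum_bf(gb),
\]
where $b$ runs over representatives of the right $K$-cosets of integral matrices in $\prod_{p\mid n}G(\Q_p)$ with $|\det b|=1/n$. The $\Lambda_{gb}$ are the lattices containing $\Lambda_g$ with index $n$, and we allow ourselves to write $f(\Lambda_{gb})$ for $f(gb)$. The adjoint $T_n^*$ is the same sum over sublattices, and $(T_n^*f)^\iota=T_n(f^\iota)$. On the $K(q)$-invariant vectors of $\pi$, the operator $T_n$ acts by $\lambda_\pi(n)$.

\subsection{Whittaker expansions}
We call $f\colon\cX\to\mathbb C$ \emph{admissible} if it is smooth and $K(q)$-invariant, its constant terms along all proper parabolic subgroups vanish, and $f$ and its first derivatives are bounded by $q^{O(1)}$. Derivatives are taken on the right, with respect to a fixed basis of the Lie algebra. We do not assume that $f$ is an eigenfunction of any operator.

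Let $\cW_f(g)=\int_{U(\Q)\backslash U(\A)}f(ug)\overline{\psi(u)}\,du$, with $\psi$ the standard generic character. Let $S$ consist of $\infty$ and the primes dividing $q$. The letter $\nu=(\nu_p)_{p\nmid q}$ denotes a collection of partitions with at most $m$ parts, almost all empty. Put
\[
N(\nu)=\prod_pp^{|\nu_p|},\qquad r(\nu)=\prod_pp^{\nu_{p,m}},\qquad d_\nu=(\mathrm{diag}(p^{\nu_{p,1}},\dots,p^{\nu_{p,m}}))_{p\nmid q}.
\]
Call $\nu$ \emph{reduced} if $r(\nu)=1$, and let $\bar\nu$ be the reduced collection obtained by deleting the columns of length $m$. For $g\in G_S$ put $c_f(\nu)=c_f(\nu;g)=\Delta(d_\nu)^{-1/2}\cW_f(gd_\nu)$, where $\Delta$ is the modulus character of the Borel subgroup. Then $c_f(\nu)=c_f(\bar\nu)$.

Rankin--Selberg unfolding \cite[Section 4]{JS} uses only Parseval's identity and the vanishing of constant terms. Together with the Iwasawa decomposition outside $S$, it gives
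\begin{equation}\label{eqn:unfold}
\int_\cX|f|^2E_t=\int_{Z_SU_S\backslash G_S}\ \sum_{\substack{\nu\text{ reduced}\\ h(gd_\nu)\leq t}}|c_f(\nu;g)|^2\,dg
\end{equation}
for bounded cuspidal $K(q)$-invariant $f$. Here $h(gd_\nu)=h(g)+\frac1m\log N(\nu)$.

Write $\nu\to_n\nu'$ if $N(\nu')=nN(\nu)$ and $\nu'_{p,1}\geq\nu_{p,1}\geq\dots\geq\nu'_{p,m}\geq\nu_{p,m}$ for all $p$. Then
\begin{equation}\label{eqn:Pieri}
c_{T_nf}(\nu)=\sum_{\nu\to_n\nu'}c_f(\nu').
\end{equation}
Indeed, the left side is a finite linear combination of the $c_f(\nu')$ with coefficients that are the same for all spherical Whittaker functions. These coefficients are determined by Shintani's formula \cite{Shintani}, Pieri's rule and the linear independence of Schur polynomials.

Finally, $f$ is \emph{of cuspidal type} if it is invariant under the kernel of $G(\Z_\ell)\to G(\mathbb F_\ell)$, and $\sum_{u\in N}f(gu)=0$ for all $g$ whenever $N$ is the unipotent radical of a proper parabolic subgroup of $G(\mathbb F_\ell)$. By the Iwasawa decomposition at $\ell$, all constant terms of such a function vanish. The property is preserved by $\iota$, by $T_n$, and by multiplication with $K$-invariant functions. A supercuspidal representation of conductor $\ell^m$ has depth zero \cite{LR}, so it contains a cuspidal representation of $G(\mathbb F_\ell)$. Hence every $\pi\in\Fsc(q)$ contains nonzero vectors of cuspidal type. There are only finitely many possibilities for $\pi_\ell$.

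\section{Hecke operators in the cusp}

Let $X$ and $a_n$ be as in \eqref{eqn:D}, and put $\xi=\log X$ and $\cT=\sum_na_nT_n$. We write $A\preccurlyeq B$ if $A\ll_{\epsilon,N}q^\epsilon B+q^{-N}$ for all $\epsilon,N>0$.

\begin{lemma}\label{lem:chart}
Let $f$ be admissible and $t\ll\log q$. Then
\begin{equation}\label{eqn:scalar}
\int_\cX|\cT f|^2E_t\preccurlyeq\int_\cX|f|^2E_{t+\xi/m+1}.
\end{equation}
If moreover $\mathbf x_1\geq t-O(1)$ on the support of $f$, then
\begin{equation}\label{eqn:column}
\sum_{n\leq2X}\int_\cX|T_nf|^2E_{t-(\log n)/m}\preccurlyeq\|f\|^2.
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{eqn:unfold} to the admissible function $F=\cT f$ or $F=T_nf$. We first remove the terms with $N(\nu)$ large. Write $g=\mathrm{diag}(y_1,\dots,y_m)k$ with $y_m=1$ and $k$ in the standard maximal compact subgroup of $G_S$. If $c_F(\nu;g)\neq0$, then $K(q)$-invariance forces $|y_i/y_{i+1}|_p\leq|q|_p^{-1}$ for $p\mid q$. The condition $h(gd_\nu)\leq t$ therefore gives $|y_1\cdots y_m|_\infty\geq N(\nu)q^{-O(1)}$. So if $N(\nu)>q^C$ with $C$ large, some ratio $|y_i/y_{i+1}|_\infty$ exceeds $q^{C/m^2-O(1)}$. Differentiating along the $i$-th simple root vector, conjugated by $k_\infty$, shows that
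\[
|y_i/y_{i+1}|_\infty|c_F(\nu;g)|\ll\sum_\partial|c_{\partial F}(\nu;g)|,
\]
where $\partial$ runs through the basis of the Lie algebra. By \eqref{eqn:unfold} for $\partial F$ and \eqref{eqn:count}, these terms contribute $O(q^{-N})$ once $C$ is large in terms of $N$.

So let $\nu$ be reduced with $N(\nu)\leq q^C$, and let $\nu\to_n\nu'$ with $n\leq2X$. By the divisor bound, there are $O(q^\epsilon)$ choices of $\nu'$ for given $(\nu,n)$, and $O(q^\epsilon)$ choices of $(\nu,n)$ for given $\nu'$. The integer $r=r(\nu')$ divides $n$, because $\nu_{p,m}=0$. It also divides $N(\nu)$, because $\nu'_{p,m}\leq\nu_{p,m-1}$. Finally, $\nu'$ is determined by $r$ and $\bar\nu'$, and
\begin{equation}\label{eqn:height}
h(gd_{\bar\nu'})=h(gd_\nu)+\frac{\log n}m-\log r.
\end{equation}

Put $b_r=\sum_{r\mid n}|a_n|^2$, so that $\sum_rb_r\ll q^\epsilon$. We use \eqref{eqn:Pieri} and apply the Cauchy--Schwarz inequality, first in $r\mid N(\nu)$ and then in $(n,\nu')$. This gives
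\[
|c_{\cT f}(\nu)|^2\ll q^\epsilon\sum_rb_r\sum_{n\leq2X}\ \sum_{\substack{\nu\to_n\nu'\\ r(\nu')=r}}|c_f(\bar\nu')|^2.
\]
Sum over $\nu$ with $h(gd_\nu)\leq t$. For fixed $r$, each $\bar\nu'$ occurs $O(q^\epsilon)$ times and satisfies $h(gd_{\bar\nu'})\leq t+\xi/m+1$. Integrating over $g$ and using \eqref{eqn:unfold}, we obtain \eqref{eqn:scalar}.

Similarly $|c_{T_nf}(\nu)|^2\ll q^\epsilon\sum_{\nu\to_n\nu'}|c_f(\bar\nu')|^2$. By \eqref{eqn:height}, the left side of \eqref{eqn:column} is $\preccurlyeq\sum_r\int|f|^2E_{t-\log r}$. On the support of $f$ the function $E_{t-\log r}$ is bounded, by \eqref{eqn:count}, and it vanishes unless $r\ll1$.
\end{proof}

Let $1\leq k<m$. If $\lambda_{k+1}(\Lambda)>2\lambda_k(\Lambda)$, let $W_k(\Lambda)$ be the span of the vectors of $\Lambda$ that are shorter than $\lambda_{k+1}(\Lambda)$. It has dimension $k$. If the ratio $\lambda_{k+1}/\lambda_k$ is large enough, then $W_{m-k}$ of the dual lattice is the annihilator of $W_k(\Lambda)$. Let $C_0$ be a sufficiently large constant depending on $m$. For $f$ of shape $x$ with $x_{k+1}-x_k\geq C_0$, define
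\[
A_{n,k}f(g)=n^{-\frac{m-1}2}\sum_{\substack{[\Lambda:\Lambda_g]=n\\ \Lambda\cap W_k(\Lambda)\subseteq\Lambda_g}}f(\Lambda).
\]
This is the part of $T_n$ that leaves the short vectors unchanged.

\begin{lemma}\label{lem:half}
Let $f$ be admissible, of cuspidal type and of shape $x$, where $\delta(x)\ll\log q$ and $x_{k+1}-x_k\geq C_0$. Then $\sum_{n\leq2X}\|A_{n,k}f\|^2\preccurlyeq\|f\|^2$.
\end{lemma}

\begin{proof}
On the open set where $\lambda_{k+1}>2\lambda_k$, the subspace $W_k(\Lambda_g)$ is locally constant. There the function
\[
w(g)=\log\covol(\Lambda_g\cap W_k(\Lambda_g))-\frac km\log|\det g|
\]
is smooth and $K$-invariant, with bounded derivatives.

Suppose that $A_{n,k}f(g)\neq0$, and let $\Lambda$ be a lattice that contributes. Then $\Lambda_g$ and $\Lambda$ have the same first $k$ minima, and $\lambda_{k+1}(\Lambda_g)\geq\lambda_{k+1}(\Lambda)$. So $W=W_k(\Lambda_g)$ is defined, and $E_{t-(\log n)/m}(g)\geq1$ for a suitable $t=x_1+O(1)$.

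Now let $\Lambda_{gb}$ be any lattice that contributes to $T_nf(g)$. Then $\lambda_{k+1}(\Lambda_{gb})\asymp\lambda_{k+1}(\Lambda)$, which is much larger than $\lambda_k(\Lambda_g)$. Hence $W_k(\Lambda_{gb})=W$, and
\[
\log[\Lambda_{gb}\cap W:\Lambda_g\cap W]=w(g)-w(gb)+\frac km\log n.
\]
The lattice contributes to $A_{n,k}f(g)$ exactly when this index is $1$. Choose a Schwartz function $\vartheta$ such that $\int\vartheta(\tau)e^{i\tau u}\,d\tau$ equals $1$ at $u=0$ and vanishes for $u\geq\log2$. Then
\[
A_{n,k}f(g)=\int_\R\vartheta(\tau)e^{i\tau w(g)}n^{i\tau k/m}\,T_n(fe^{-i\tau w})(g)\,d\tau.
\]
It follows that for every $g\in\cX$,
\[
|A_{n,k}f(g)|^2\ll E_{t-(\log n)/m}(g)\int_\R|\vartheta(\tau)|\,|T_n(fe^{-i\tau w})(g)|^2\,d\tau.
\]
The range $|\tau|>q$ is negligible. For $|\tau|\leq q$ the function $fe^{-i\tau w}$ is of cuspidal type and admissible, so \eqref{eqn:column} completes the proof.
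\end{proof}

For $x,x'\in\mathcal C$ put
\begin{equation}\label{eqn:ab}
z_i=x_i'-\frac\xi m,\qquad \alpha=\sum_i(x_1-z_i)_+,\qquad \alpha^*=\sum_i(x_i-z_m)_+.
\end{equation}

\begin{proposition}\label{prop:local}
Let $f$ and $f'$ be admissible and of cuspidal type, with shapes $x$ and $x'$ of depth $O(\log q)$. Then $\langle\cT f',f\rangle=0$ unless $z_i\leq x_i+O(1)$ for all $i$, and
\begin{equation}\label{eqn:mixed}
|\langle\cT f',f\rangle|^2\preccurlyeq e^{\min\{\alpha,\alpha^*\}}\|f'\|^2\|f\|^2.
\end{equation}
If $z_{k+1}\geq x_k+2C_0$ for some $k$, then
\begin{equation}\label{eqn:pure}
|\langle\cT f',f\rangle|^2\preccurlyeq\|f'\|^2\|f\|^2.
\end{equation}
\end{proposition}

\begin{proof}
The inner product involves pairs $\Lambda\subseteq\Lambda'$ of index $n\asymp X$, with $\Lambda$ in the support of $f$ and $\Lambda'$ in that of $f'$. If we scale $\Lambda$ to have covolume one, then $\lambda_i(\Lambda)\asymp e^{x_i}$ and $\lambda_i(\Lambda')\asymp e^{z_i}$. This proves the first claim.

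On the support of $f$ we have $E_t\geq1$ for some $t=x_1+O(1)$. On the support of $f'$ we have $E_{t+\xi/m+1}\ll e^\alpha$ by \eqref{eqn:count}. Thus \eqref{eqn:scalar} and the Cauchy--Schwarz inequality give \eqref{eqn:mixed} with $\alpha$. The same argument applied to $\langle\sum_n\overline{a_n}T_n(f^\iota),(f')^\iota\rangle$ gives it with $\alpha^*$.

Now let $z_{k+1}\geq x_k+2C_0$. By the first claim we may assume that both $x$ and $x'$ have a gap of size at least $C_0$ at $k$. For every pair as above we have $\lambda_k(\Lambda)<\lambda_{k+1}(\Lambda')$, so $W_k(\Lambda)$ and $W_k(\Lambda')$ are the same subspace $W$. There is exactly one lattice $\Lambda_0$ with
\[
\Lambda\subseteq\Lambda_0\subseteq\Lambda',\qquad \Lambda'\cap W\subseteq\Lambda_0,\qquad \Lambda_0\subseteq\Lambda+W,
\]
namely $\Lambda_0=\Lambda+(\Lambda'\cap W)$. The second condition is the one that defines $A_{n_2,k}$. The third is the one that defines $A_{n_1,m-k}$ for the dual lattices. Taking $\Lambda_0$ as the variable of integration, which is a right translation, we obtain
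\[
\langle T_nf',f\rangle=\sum_{n_1n_2=n}\big\langle A_{n_2,k}f',(A_{n_1,m-k}f^\iota)^\iota\big\rangle\qquad(X<n\leq2X).
\]
By the Cauchy--Schwarz inequality,
\[
|\langle\cT f',f\rangle|^2\leq\Big(\sum_{n_1,n_2}|a_{n_1n_2}|^2\Big)\Big(\sum_{n_2\leq2X}\|A_{n_2,k}f'\|^2\Big)\Big(\sum_{n_1\leq2X}\|A_{n_1,m-k}f^\iota\|^2\Big).
\]
The divisor bound and Lemma \ref{lem:half} give \eqref{eqn:pure}.
\end{proof}

\section{Proof of Theorem \ref{thm:LV}}

We refer to the two assertions of the theorem as the supercuspidal case and the general case. We may assume that $q$ is large.

\subsection{A lower bound for the mass}

\begin{lemma}\label{lem:start}
Let $\cR$ be a nonempty subset of $\cF(q)$, or of $\Fsc(q)$ in the supercuspidal case. There are $\mathrm{SO}(m)K(q)$-invariant unit vectors $\phi_\pi\in\pi$, for $\pi\in\cR$, which are of cuspidal type in the supercuspidal case and have the following property. For some unit vector $\phi$ in their span and some $x^0\in\mathcal C$ of depth $(m-1)\log q+O(1)$, we have
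\[
\int_{\Omega(x^0,2)}|\phi|^2\gg|\cR|q^{1-m-\epsilon}.
\]
In particular, $|\cF(q)|\ll q^{m-1+\epsilon}$.
\end{lemma}

\begin{proof}
Put $q_1=q/\ell^m$ in the supercuspidal case. In the general case put $q_1=q$ and ignore all references to $\ell$. Let $\phi_\pi^0\in\pi$ have the Whittaker function $\prod_v\cW_v$, chosen as follows. At $p\neq\ell$ take the newvector \cite{JPSS} with $\cW_p(1)=1$. At $\ell$ take a vector of cuspidal type that depends only on $\pi_\ell$. At $\infty$ take the completed spherical Jacquet--Whittaker function, twisted by the sign character if necessary.

By the Rankin--Selberg method \cite[Section 4]{JS},
\[
\|\phi_\pi^0\|^2\ll q^\epsilon\operatorname*{Res}_{s=1}L^q(s,\pi\times\tilde\pi)\prod_{v\in S}\int_{U_v\backslash P_v}|\cW_v|^2,
\]
where $P$ is the mirabolic subgroup. For $p\mid q_1$ the newvector is given on $P_p$ by Shintani's formula in the parameters $\alpha_{j,\pi}(p)$ \cite{Matringe}. So the local integral is at most $\prod_{i,j}(1-\alpha_{i,\pi}(p)\overline{\alpha_{j,\pi}(p)}/p)^{-1}$, which is $O(1)$ by \eqref{eqn:LRS}. The archimedean parameters lie in a compact set and have real parts bounded by $\theta_m$, so Stade's formula \cite{Stade} shows that the archimedean integral is $O(1)$. By \eqref{eqn:Li} we conclude that $\|\phi_\pi^0\|\ll q^\epsilon$.

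The function $\cW_\infty$ is nonzero and depends continuously on the parameters. By compactness there are a subset $\cR'\subseteq\cR$ with $|\cR'|\gg|\cR|$, a constant $c$ of modulus one, and a compact set $B\subseteq G(\R)\times G(\Q_\ell)$ with nonempty interior, taken from a fixed finite list, such that $\re(c\,\cW_\infty\cW_\ell)\gg1$ on $B$ for all $\pi\in\cR'$. The unit vector $\phi^0=|\cR'|^{-1/2}\sum_{\pi\in\cR'}\phi_\pi^0/\|\phi_\pi^0\|$ then satisfies
\[
\int_{\mathcal U}|\phi^0(ug)|^2\,du\geq|\cW_{\phi^0}(g)|^2\gg|\cR|q^{-\epsilon}\qquad\text{for }g\in B'=B\times\prod_{p\neq\ell}K_0(q_1)_p,
\]
where $\mathcal U\subseteq U(\R)U(\widehat\Z)$ is a bounded fundamental domain for $U(\Q)\backslash U(\A)$. The set $B'$ has measure $\gg q^{1-m-\epsilon}$. The set $\mathcal UB'$ lies in a fixed compact set, so modulo the centre it maps to $\cX$ with bounded multiplicity. Hence $\phi^0$ has mass $\gg|\cR|q^{1-m-\epsilon}$ on the image of $\mathcal UB'$.

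Let $d=\mathrm{diag}(1,\dots,1,q_1)\in\prod_{p\mid q_1}G(\Q_p)$. Put $\phi_\pi(g)=\phi_\pi^0(gd^{-1})/\|\phi_\pi^0\|$ and $\phi(g)=\phi^0(gd^{-1})$. These functions are $K(q)$-invariant. For $g\in\mathcal UB'$, the lattice $\Lambda_{gd}$ contains $\Lambda_g$ with index $q_1$, and it contains a bounded nonzero multiple of $e_m/q_1$. By Minkowski's theorem its minima are of size $q^{-1},1,\dots,1$. So the image of $\mathcal UB'd$ is covered by $O(1)$ sets $\Omega(x^0,2)$ with $\delta(x^0)=(m-1)\log q+O(1)$, and one of them carries the required mass.
\end{proof}

\subsection{A recursion for the mass}
Let $\cR$ be the set counted in Theorem \ref{thm:LV}, let $\cH$ be the span of the $\phi_\pi$, and define
\[
\cM(x)=\sup_{\phi\in\cH,\ \|\phi\|=1}\int_{\Omega(x,2)}|\phi|^2\leq1.
\]
We need a crude a priori bound. There is a constant $C_1$ such that, for a unit vector $\phi\in\cH$,
\begin{equation}\label{eqn:decay}
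|\phi(g)|+\sum_\partial|\partial\phi(g)|\ll q^{C_1}e^{-\delta(\mathbf x(g))}.
\end{equation}
This follows from the usual proof of rapid decay. Write $\delta=\delta(\mathbf x(g))$. All derivatives of $\phi$ have norm $O(1)$, since $\phi$ is $\mathrm{SO}(m)$-invariant and the Laplace eigenvalues are bounded. By Sobolev's inequality they are $\ll(qe^\delta)^{O(1)}$ pointwise, with an exponent that does not depend on the order. For $g$ in a Siegel set, some simple root is $\gg e^{\delta/m^2}$. Along the corresponding abelian unipotent radical, $\phi$ is periodic modulo $q$ and has mean zero. Integrating by parts $j$ times gains $(qe^{-\delta/m^2})^j$, which proves \eqref{eqn:decay}. In particular, elements of $\cH$ of norm at most one are admissible.

\begin{lemma}\label{lem:recursion}
Let $x\in\mathcal C$ have depth $\delta\ll\log q$, and put $s=\delta-\xi$. Then
\[
\cM(x)\preccurlyeq X^{-y}\sup_{x'}e^{\omega}\cM(x'),
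\]
where $x'\in\mathcal C$ runs over points of depth $\delta'\geq s-O(1)$, and
\begin{equation}\label{eqn:omega1}
\omega=\max\{\tfrac12(\delta'-s),-s\}.
\end{equation}
In the supercuspidal case, if $s\geq0$, we may take instead
\begin{equation}\label{eqn:omega2}
\omega=\frac12\min\Big\{\delta'-s,\Big(\xi-\frac s{m-1}\Big)_+\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
The operator $\sum_n\overline{a_n}T_n$ acts on $\phi_\pi^\iota$ by $\overline{D(\pi)}$. Replacing $\cH$ by $\cH^\iota$ if necessary, we may therefore assume that $x_1=-\delta/m$. Let $\phi\in\cH$ be a unit vector. Since $\cT\phi_\pi=D(\pi)\phi_\pi$, we have
\[
\phi=\cT\phi',\qquad \phi'\in\cH,\qquad \|\phi'\|^2\leq X^{-y}.
\]
Let $x'$ run through a maximal $1$-separated subset of $\mathcal C$. Only points with $z_1\leq x_1+O(1)$ will occur, that is, with
\begin{equation}\label{eqn:x1}
x_1'\leq-s/m+O(1).
\end{equation}
These have $\delta'\geq s-O(1)$. In \eqref{eqn:ab} we have $\alpha=\sum_i(-s/m-x_i')_+$. The $x_i'$ lie in $[-\delta'/m,\delta'/m]$ and have mean zero, so convexity gives
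\begin{equation}\label{eqn:alpha}
\alpha\leq\tfrac12(\delta'-s)_++\tfrac12(-\delta'-s)_+\leq\max\{\tfrac12(\delta'-s),-s\}+O(1).
\end{equation}
By \eqref{eqn:scalar} with $t=x_1+O(1)$ and by \eqref{eqn:count},
\[
\int_{\Omega(x,2)}|\phi|^2\leq\int_\cX|\cT\phi'|^2E_t\preccurlyeq X^{-y}\sum_{x'}e^\alpha\cM(x'),
\]
where the sum is restricted by \eqref{eqn:x1}. By \eqref{eqn:decay}, all but $O((\log q)^m)$ terms have a negligible sum. This proves the first assertion.

In the supercuspidal case, pull back along $\mathbf x$ a smooth partition of unity $\chi_{x'}$, with $\chi_{x'}$ supported in $\Omega(x',2)$. Pull back also a cutoff $0\leq\chi\leq1$ that equals $1$ on $\Omega(x,2)$ and is supported in $\Omega(x,3)$. All these functions can be chosen with bounded derivatives. Then
\begin{equation}\label{eqn:split}
\|\chi\phi\|^2=\sum_{x'}\langle\cT(\chi_{x'}\phi'),\chi^2\phi\rangle,
\end{equation}
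and Proposition \ref{prop:local} applies to each term. A nonzero term has $z_i\leq x_i+O(1)$ for all $i$. Since $\sum_i(x_i-z_i)=\xi$, there are $O((\log q)^m)$ such terms. We claim that the square of each is $\preccurlyeq e^\omega\|\chi_{x'}\phi'\|^2\|\chi\phi\|^2$ in absolute value, with $\omega$ as in \eqref{eqn:omega2}.

If \eqref{eqn:pure} applies, this is clear. Otherwise $z_{k+1}<x_k+2C_0$ for all $k$. By \eqref{eqn:x1} and $x_m'\geq-x_1'/(m-1)$, we have
\[
z_m-x_1=x_m'+\frac sm\geq\frac s{m-1}-O(1).
\]
The following statements hold up to errors $O(1)$. The intervals $[z_i,x_i]$ have total length $\xi$, and they cover $[x_1,z_m]$. Their parts to the left of $x_1$ have total length $\alpha$, and their parts to the right of $z_m$ have total length $\alpha^*$. Therefore
\[
\alpha+\alpha^*\leq\xi-\frac s{m-1}+O(1).
\]
Together with \eqref{eqn:alpha} this gives $\min\{\alpha,\alpha^*\}\leq\omega+O(1)$, and the claim follows from \eqref{eqn:mixed}. We insert it into \eqref{eqn:split} and use $\|\chi_{x'}\phi'\|^2\leq X^{-y}\cM(x')$ to finish the proof.
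\end{proof}

\subsection{Solving the recursion}

\begin{lemma}\label{lem:weight}
Let $0<v\leq1$ with $v\neq\frac12$. Define $\omega$ by \eqref{eqn:omega1} if $v>\frac12$, and by \eqref{eqn:omega2} if $v<\frac12$. There is a function $\Phi$ on $[0,\infty)$ with
\[
(v\delta-\kappa(v)\xi)_+\leq\Phi(\delta)\leq\delta
\]
and the following property. If $\Phi(\delta)>0$, $s=\delta-\xi$ and $\delta'\geq s-O(1)$, then
\begin{equation}\label{eqn:super}
\Phi(\delta)+\omega\leq\Phi(\delta')+v\xi+O(1).
\end{equation}
If $v<\frac12$, then $\Phi(\delta)>0$ implies $s>0$.
\end{lemma}

\begin{proof}
For $v>\frac12$ take $\Phi(\delta)=v(\delta-(1-v)\xi)_+$. If $\omega=\frac12(\delta'-s)$, then $\omega\leq v(\delta'-s)+O(1)$, so
\[
\Phi(\delta)+\omega-v\xi\leq v(\delta'-(1-v)\xi)+O(1)\leq\Phi(\delta')+O(1).
\]
If $\omega=-s$, then $\Phi(\delta)+\omega-v\xi=-(1-v)(\delta-(1-v)\xi)\leq0$.

For $v<\frac12$ put $w=1-2v$ and $u=s/((m-1)\xi)$. Define $\Phi$ by $\Phi(0)=0$ and
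\[
\Phi'(\delta)=\begin{cases}0&\text{if }u\leq w,\\ \frac12-\frac w{2u}&\text{if }w\leq u\leq1,\\ v&\text{if }u\geq1.\end{cases}
\]
This function is convex. For $u\geq1$, integration gives
\[
\Phi(\delta)=(m-1)\xi\Big(vu-\frac w2\log\frac1w\Big)=v\delta-\kappa(v)\xi,
\]
and by convexity the right side is a lower bound everywhere. Now let $u>w$ and $r=\Phi'(\delta)$. By \eqref{eqn:omega2} we have $\delta-\delta'\leq\xi-2\omega$ and $2\omega\leq\xi(1-u)_+$. Convexity then gives
\[
\Phi(\delta)-\Phi(\delta')+\omega\leq r(\xi-2\omega)+\omega\leq\xi\big(r+(\tfrac12-r)(1-u)_+\big)=v\xi.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LV}]
Fix $v$ slightly smaller than $y$, with $v>\frac12$ if $y>\frac12$. Let $\Phi$ be as in Lemma \ref{lem:weight}, and put
\[
M=\sup_{x\in\mathcal C}e^{\Phi(\delta(x))}\cM(x).
\]
This is finite by \eqref{eqn:decay}. The expression under the supremum is $O(1)$ if $\Phi(\delta(x))=0$, and by \eqref{eqn:decay} also if $\delta(x)\geq2C_1\log q$. For all other $x$, Lemma \ref{lem:recursion} and \eqref{eqn:super} show that it is $\ll q^\epsilon X^{v-y}M+1$. Hence
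\[
M\ll1+q^{\epsilon-\eta(y-v)}M.
\]
Taking $\epsilon<\eta(y-v)$, we find that $M\ll1$. Lemma \ref{lem:start} now gives
\[
|\cR|\ll q^{m-1+\epsilon}\cM(x^0)\ll q^{m-1+\epsilon}e^{-\Phi(\delta(x^0))}\ll q^{(m-1)(1-v)+\epsilon}X^{\kappa(v)}.
\]
Since $\kappa$ is continuous from the left, the theorem follows on taking $v$ close to $y$.
\end{proof}

\section{Proofs of Theorems \ref{thm:ZDE}, \ref{thm:ZDE2} and \ref{thm:Lindelof}}

If $\sigma=\frac12$ or $T>q^m$, the theorems follow from the bounds $|\cF(q)|\ll q^{m-1+\epsilon}$ and $N_\pi(\frac12,T)\ll T\log qT$. So let $\sigma>\frac12$ and $T\leq q^m$, and let $q$ be large. Fix $\epsilon>0$ so small that $\sigma_1=\sigma-\epsilon$ exceeds $\frac12$, and exceeds $\frac34$ if $\sigma$ does. Put
\[
Y=q^\epsilon,\qquad H=Y^{\epsilon/(10m)},\qquad X_0=(qT^m)^{1/2}Y,
\]
except that for Theorem \ref{thm:Lindelof} we take $X_0=Y$.

Let $X$ run over the integral powers of $\sqrt2$, and $j$ over the integers with $|j|\leq T+3H$. Call $\pi$ \emph{good} if all of the following hold:
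\begin{align}
\Big|\sum_{\substack{X<n\leq2X\\ (n,q)=1}}\lambda_\pi(n)n^{-ij}\Big|&\leq2X^{\sigma_1}&&(H\leq X\leq X_0),\label{eqn:good1}\\
\Big|\sum_{\substack{X<n\leq2X\\ (n,dq)=1}}\mu(n)\lambda_\pi(n)n^{-ij}\Big|&\leq2X^{\sigma_1}&&(H\leq X\leq Y,\ d\leq Y),\label{eqn:good2}\\
|\lambda_\pi(d)|&\leq d^{\sigma_1-1/2}&&(H\leq d\leq Y,\ (d,q)=1).\label{eqn:good3}
\end{align}

\begin{lemma}\label{lem:detect}
If $\pi$ is good, then $N_\pi(\sigma,T)=0$.
\end{lemma}

\begin{proof}
Let $F$ be smooth and supported in $(1,2)$, with bounded derivatives, and let $|t|\leq T+2H$. Expand $F(e^u)e^{-itu}$ in a Fourier series on an interval of length $2\pi$. The coefficient of $e^{-iju}$ is $\ll_B(1+|j-t|)^{-B}$. So \eqref{eqn:good1}, or the trivial bound if $X<H$, gives
\begin{equation}\label{eqn:smooth}
\sum_{(n,q)=1}\lambda_\pi(n)n^{-it}F(n/X)\ll HX^{\sigma_1}\qquad(X\leq X_0).
\end{equation}
In the same way \eqref{eqn:good2} gives the analogous bound for $\mu(n)\lambda_\pi(n)$ with $(n,dq)=1$, for $X,d\leq Y$. We apply these bounds after a smooth partition of unity. Fix a smooth function $w$ that equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. Its Mellin transform $\tilde w$ has a simple pole at $0$ with residue $1$ and decays rapidly in vertical strips.

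We first bound the $L$-function. In \eqref{eqn:AFE} factor $n=n_0n'$ with $n_0\mid q^\infty$ and $(n',q)=1$. By \eqref{eqn:LRS}, both $\sum_{n_0}|\lambda_\pi(n_0)|n_0^{-1/2}$ and the ratio $L^q/L$ on the critical line are $\ll q^{o(1)}$. Hence \eqref{eqn:smooth} gives
\[
L^q(\tfrac12+it,\pi)\ll H^2X_0^{\sigma_1-1/2}\qquad(|t|\leq T+2H).
\]
In the setting of Theorem \ref{thm:Lindelof}, this bound holds by hypothesis instead. For $s=\sigma_1+it$, shifting a contour gives
\[
L^q(s,\pi)=\sum_{(n,q)=1}\frac{\lambda_\pi(n)}{n^s}w\Big(\frac n{X_0}\Big)-\frac1{2\pi i}\int_{(\frac12-\sigma_1)}L^q(s+u,\pi)X_0^u\tilde w(u)\,du.
\]
The range $|\im u|>H$ is negligible by the convexity bound. Therefore
\begin{equation}\label{eqn:Lbound}
L^q(\sigma_1+it,\pi)\ll H^2\qquad(|t|\leq T+H).
\end{equation}

Next, let $\mu_\pi(n)$ be the coefficients of $1/L(s,\pi)$, and put $M(s)=\sum_{(n,q)=1}\mu_\pi(n)n^{-s}w(n/Y)$. Write $n=dn'$ with $d$ squarefull, $n'$ squarefree and $(d,n')=1$. Then $\mu_\pi(n)=\mu_\pi(d)\mu(n')\lambda_\pi(n')$. The number $\mu_\pi(p^k)$ vanishes for $k>m$, and for $1\leq k\leq m$ it is the sum of $(-1)^r\lambda_\pi(p^{k_1})\cdots\lambda_\pi(p^{k_r})$ over the compositions $k=k_1+\dots+k_r$. So $\mu_\pi(d)$ is a signed sum of $d^{o(1)}$ products $\lambda_\pi(d_1)\cdots\lambda_\pi(d_m)$ with $d_1\cdots d_m=d$. By \eqref{eqn:good3}, and the trivial bound for $d_i<H$, we get $\mu_\pi(d)\ll H^md^{\sigma_1-1/2+o(1)}$ for $d\leq Y$. The sum over $n'$ is $\ll H\log q$. Thus
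\begin{equation}\label{eqn:Mbound}
M(\sigma_1+it)\ll H^{m+1}q^{o(1)}\sum_{\substack{d\leq Y\\ d\text{ squarefull}}}d^{-1/2}\ll H^{m+2}\qquad(|t|\leq T+H).
\end{equation}

Suppose that $\rho=\beta+i\gamma$ is a zero of $L(s,\pi)$ with $\beta\geq\sigma$ and $|\gamma|\leq T$. Then $L^q(\rho,\pi)=0$. The Dirichlet coefficients of $L^qM$ vanish for $1<n\leq Y/2$, so
\[
1=\frac1{2\pi i}\int_{(2)}L^q(\rho+u,\pi)M(\rho+u)(Y/2)^u\tilde w(u)\,du.
\]
The zero cancels the pole at $u=0$, and we may move the contour to $\re u=\sigma_1-\beta\leq-\epsilon$. By \eqref{eqn:Lbound} and \eqref{eqn:Mbound} the integral is $\ll Y^{-\epsilon}H^{m+4}=o(1)$, a contradiction.
\end{proof}

There are $\ll Tq^{O(\epsilon)}$ conditions in \eqref{eqn:good1}--\eqref{eqn:good3}. Apply Theorem \ref{thm:LV} to each of them, with $y=2\sigma_1-1$. For \eqref{eqn:good3} the polynomial has a single term and $X=d/2$. Each condition fails for $\ll V(q)^{2(1-\sigma_1)+\epsilon}X_0^{\kappa(2\sigma_1-1)}$ members of the relevant family, and each member has $O(T\log q)$ zeros up to height $T$. By Lemma \ref{lem:detect},
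\[
\sum_\pi N_\pi(\sigma,T)\ll T^2q^{O(\epsilon)}V(q)^{2(1-\sigma)}X_0^{\kappa(2\sigma_1-1)}.
\]
With $X_0=Y$ this is Theorem \ref{thm:Lindelof}. With $X_0=(qT^m)^{1/2}Y$ the exponent of $T$ is at most $2+m^2/4\leq m^2$. Taking $\epsilon$ small, we obtain Theorem \ref{thm:ZDE2} and the first bound in Theorem \ref{thm:ZDE}.

It remains to check the second bound in Theorem \ref{thm:ZDE}. For $\sigma>\frac34$ we have $\frac12\kappa(2\sigma-1)\leq1-\sigma$. For $\sigma\leq\frac34$ put $u=3-4\sigma\in[0,1]$. Then
\[
\frac{\kappa(2\sigma-1)}{2(1-\sigma)}=\frac{1-u}{1+u}+(m-1)\frac{u\log(1/u)}{1+u}\leq1+0.279(m-1),
\]
since the maximum of the last fraction is the root $0.27846\ldots$ of $1+u+\log u=0$. \qed

\section{Proofs of Theorems \ref{thm:Ramanujan} and \ref{thm:moments}}

\subsection{Proof of Theorem \ref{thm:Ramanujan}}
Suppose that $|\alpha_{1,\pi}(p)|\geq p^\theta$, and choose $k$ with $p^k\asymp q^\epsilon$. Compare the coefficients of $x^k$ in
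\[
\frac1{1-\alpha_{1,\pi}(p)x}=\prod_{j=2}^m(1-\alpha_{j,\pi}(p)x)\sum_{i\geq0}\lambda_\pi(p^i)x^i.
\]
Since $p$ is fixed, \eqref{eqn:LRS} shows that $|\lambda_\pi(p^{k-j})|\gg p^{k\theta}$ for some $0\leq j<m$. For each $j$ apply Theorem \ref{thm:LV} to $D(\pi)=\lambda_\pi(p^{k-j})$, with $X=p^{k-j}/2$ and $y=2\theta-\epsilon$. This gives the bound $V(q)^{1-2\theta+O(\epsilon)}$. If $\theta>\frac14$ and $\epsilon$ is small, then $y>\frac12$, so the argument applies to all of $\cF(q)$. \qed

\subsection{Proof of Theorem \ref{thm:moments}}
By \eqref{eqn:Li} we have $|D(\pi)|^2\leq X^{1+\epsilon}$ for large $q$. The forms with $|D(\pi)|^2\leq X^\epsilon$ contribute $\ll V(q)q^{O(\epsilon)}$ by Lemma \ref{lem:start}. Divide the others into $O(1/\epsilon)$ classes $X^y\leq|D(\pi)|^2\leq X^{y+\epsilon}$ with $\epsilon\leq y\leq1$. By Theorem \ref{thm:LV}, each class contributes
\[
\ll q^{O(\epsilon)}X^{m/2}V(q)^{1-y}X^{ky}\leq q^{O(\epsilon)}X^{m/2}(V(q)+X^k).
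\]
This completes the proof. \qed

\end{document}
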